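\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\PP}{\mathbb{P}}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Exponential mixing for mKdV and KdV]{Exponential mixing and the Bernoulli property\\ for mKdV and KdV in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

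\begin{abstract}
Forlano, Killip, and Vi\c{s}an constructed a flow for the real defocusing mKdV equation on the line that preserves Gibbs measure. We prove that, at every temperature and chemical potential, this flow is Bernoulli of infinite entropy and that time correlations of local observables decay exponentially. A central limit theorem for time averages follows. The same conclusions hold for KdV with the Miura image of Gibbs measure.

The reason is that, in equilibrium, information travels in only one direction. We show this by means of an exact formula for the difference of two solutions whose initial data agree on a half-line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of real solutions to the defocusing modified Korteweg--de Vries equation
\begin{equation}\label{mkdv}\tag{mKdV}
\partial_t q=-\partial_x^3q+6q^2\partial_xq,\qquad x\in\R,
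\end{equation}
in thermal equilibrium. At inverse temperature $\beta>0$ and chemical potential $\mu\in\R$, equilibrium is described by the Gibbs state, whose formal expression is
\[
d\nu=\tfrac1Z\exp\Bigl\{-\beta\int \tfrac12(\partial_xq)^2+\tfrac12q^4-\tfrac\mu2q^2\,dx\Bigr\}\,dq .
\]
Rigorously, $\nu$ is the law of a stationary diffusion indexed by $x$. Its samples are unbounded and are as rough as Brownian paths.

Invariance of the Gibbs measure on the circle is due to Bourgain \cite{B}. On the line, Forlano, Killip, and Vi\c{s}an \cite[Theorem~1.1]{FKV} proved that for all $\beta$ and $\mu$, solutions of \eqref{mkdv} define a group $\Phi(t)$ of transformations preserving $\nu$. Invariance says that equilibrium persists. It does not say that a disturbed system returns to equilibrium, or that time averages agree with ensemble averages. On the circle both fail, because of the conservation laws. We show that on the line both hold in a very strong form.

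We call $F:C(\R)\to\R$ a \emph{local observable} if there are a compact interval $I$ and a constant $C$ so that
\[
|F(q)-F(\tilde q)|\le C\bigl(1+\|q\|_{L^\infty(I)}+\|\tilde q\|_{L^\infty(I)}\bigr)^C\|q-\tilde q\|_{L^\infty(I)} .
\]
Polynomials in finitely many values of $q$ are examples.

\begin{theorem}\label{T:main}
Fix any $\beta>0$ and $\mu\in\R$. Let $q^0$ have law $\nu$ and let $q(t)=\Phi(t,q^0)$.

\textup{(a)} There are $c,v>0$, depending only on $\beta$ and $\mu$, with the following property. If $F$ is a local observable and $G\in L^2(\nu)$ depends only on the restriction of its argument to $(-\infty,R]$, then
\begin{equation}\label{E:main}
\bigl|\Cov\bigl(F(q(t,\cdot+x)),\,G(q^0)\bigr)\bigr|\le C_{F,R}\,\|G\|_{L^2(\nu)}\,e^{-c(x+vt)}
\end{equation}
for all $t\ge0$ and $x\in\R$. In particular, time correlations of local observables decay exponentially.

\textup{(b)} The group $\Phi$ is a Bernoulli flow of infinite entropy.

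\textup{(c)} For every local observable $F$, as $t\to\infty$,
\[
\frac1{\sqrt t}\int_0^t\bigl[F(q(t'))-\E F(q^0)\bigr]\,dt'
\]
converges in law to a centered Gaussian of variance $\int_\R\Cov\bigl(F(q(t')),F(q^0)\bigr)\,dt'$.
\end{theorem}

By Ornstein's theorem, part (b) identifies the flow up to isomorphism: for all $\beta$ and $\mu$, it is isomorphic to the group of translations acting on white noise. In particular, it is ergodic, mixing of all orders, and Kolmogorov, and it has countable Lebesgue spectrum. No smallness or convexity is assumed, so the double-well regime $\mu\gg1$, in which $\nu$ describes a gas of kinks, is included.

The asymmetry in \eqref{E:main} is real. Proposition~\ref{P:lower} shows that for each $t\geq1$ there are points $x$ at which the two-point function has size at least a multiple of $1/t$. Thus correlations are carried off to the left, rather than destroyed. We do not determine the best values of $c$ and $v$, and we do not treat frames of reference that move to the left at speed $v$ or more.

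Strong ergodic properties of infinite systems are classical for the ideal gas \cite{VS}, for hard rods \cite{AGL}, and for harmonic crystals \cite{LL}. For nonlinear dispersive equations, the closest result that we know is due to Zhang and Liu \cite{ZL}. They proved that the flow of
\begin{equation}\label{kdv}\tag{KdV}
\partial_tw=-\partial_x^3w+6w\partial_xw
\end{equation}
on the line is mixing with respect to white noise, as conjectured by Killip, Murphy, and Vi\c{s}an \cite{KMV}. Their proof combines Anderson localization, double commutation, and a Hopf argument. It gives neither a rate nor the Bernoulli property, and it concerns a different measure. Our proof uses none of these three tools. Like theirs, it exploits the sign of a flux associated with the Lax operator.

The paper \cite{FKV} also shows that \eqref{kdv} preserves the image of $\nu$ under the Miura map $w=\partial_xq+q^2$. Our results pass to this system.

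\begin{theorem}\label{T:kdv}
For all $\beta$ and $\mu$, the \eqref{kdv} flow on the Miura image of $\nu$ is Bernoulli of infinite entropy. If $F$ and $G$ are Lipschitz or polynomial functions of finitely many pairings $\langle\varphi_j,w\rangle$ with $\varphi_j\in C_c^\infty(\R)$, then $\Cov(F(w(t)),G(w(0)))$ decays exponentially, at a rate independent of $F$ and $G$. The central limit theorem also holds for such $F$.
\end{theorem}

\subsection{Overview of the paper}
Everything rests on Theorem~\ref{T:one}. It says that two equilibrium solutions whose data agree on $[0,\infty)$ differ by $O(e^{-c(x+vt)})$ at $(t,x)$, for $t\ge0$. Thus, up to exponentially small errors, the future near the origin is a function of the data far to the right. By reflection, the past is a function of the data far to the left. Under $\nu$, these two pieces of data are almost independent.

Section~\ref{S:2} recalls what we need from \cite{FKV} and records two consequences.

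Section~\ref{S:3} is deterministic. We first solve the Lax pair of \cite{AKNS} for solutions that are merely continuous. For the evolution of Weyl solutions in smoother settings, see \cite{Ko,LY,S}. We then prove a monotonicity formula for the Weyl solution, Proposition~\ref{P:mono}. This is a logarithmic relative of Kato's smoothing identity \cite{Ka}, used with a moving weight as in the work of Martel and Merle \cite{MM}. Finally, Proposition~\ref{P:formula} writes the difference of two solutions as a contour integral of their Weyl solutions. The idea of applying the Phragm\'en--Lindel\"of principle to an entire function built from two potentials comes from proofs of the Borg--Marchenko theorem; see in particular \cite{Be}.

Section~\ref{S:4} combines these results to prove Theorem~\ref{T:one}. The argument does not require any prior knowledge of decorrelation in time: it only uses the law of the solution at each single time. Theorem~\ref{T:main} is proved in Section~\ref{S:5} and Theorem~\ref{T:kdv} in Section~\ref{S:6}.

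\subsection*{Notations}
The spectral parameter is always $\kappa=a+ib$. We write $\|\cdot\|_k$ for the norm of $L^k(d\PP)$ and use the Pauli matrices
\[
\sigma_1=\bigl[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr],\qquad
i\sigma_2=\bigl[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr],\qquad
\sigma_3=\bigl[\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\bigr].
\]
The total variation distance between two probability measures is the largest difference between the masses they give to an event.

\section{Gibbs measures and Gibbs solutions}\label{S:2}

The scaling $q\mapsto\lambda q(\lambda^3t,\lambda x)$ with $\lambda=\beta^{1/3}$ reduces matters to $\beta=1$, with a new value of $\mu$. We make this reduction and allow constants to depend on $\mu$.

Let $\LL=-\frac12\partial_\xi^2+\frac12\xi^4-\frac\mu2\xi^2+\text{const}$, with the constant chosen so that the lowest eigenvalue is zero. This operator has compact resolvent. Its normalized ground state $\phi_0$ is positive and even. The Gibbs measure $\nu$ on $C(\R)$ is defined by
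\begin{equation}\label{FK}
\E\prod_{j=1}^nf_j(q(x_j))=\bigl\langle\phi_0,f_1e^{-(x_2-x_1)\LL}f_2\cdots e^{-(x_n-x_{n-1})\LL}f_n\phi_0\bigr\rangle
\end{equation}
for $x_1<\dots<x_n$. It is the law of a stationary Markov process and is invariant under $x\mapsto-x$.

\begin{proposition}[{\cite[Propositions 2.1 and 2.2, Corollary 2.14]{FKV}}]\label{P:facts}
Let $q$ have law $\nu$.

\textup{(i)} All moments of $\|q\|_{L^\infty([0,1])}$ are finite. The finite-dimensional marginals of $q$ have bounded densities.

\textup{(ii)} For some $\eps>0$ and all $d\geq1$, the kernel $e^{-d\LL}(\xi,\xi')-\phi_0(\xi)\phi_0(\xi')$ has $L^2(\R^2)$ norm $O(e^{-\eps d})$.

\textup{(iii)} The process $B(x)=q(x)-q(0)-\int_0^x(\phi_0'/\phi_0)(q(x'))\,dx'$, $x\geq0$, is a standard Brownian motion.
\end{proposition}

Note that the drift in (iii) is square-integrable, as $\E|(\phi_0'/\phi_0)(q(x))|^2=\|\phi_0'\|_{L^2}^2$.

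\begin{definition}
A continuous function $q:\R^2\to\R$ is an \emph{admissible solution} if it solves $q_t=\partial_x(-q_{xx}+2q^3)$ in the sense of distributions and $|q(t,x)|\lesssim\langle x\rangle^{1/4}$ uniformly for $t$ in each compact set. A \emph{Gibbs solution} is a random element $q$ of $C(\R^2)$ that is almost surely an admissible solution and such that $q(t)$ has law $\nu$ for each $t$.
\end{definition}

Space-time translations and the reflection $(t,x)\mapsto(-t,-x)$ take Gibbs solutions to Gibbs solutions.

\begin{theorem}[{\cite[Theorem 6.1]{FKV}}]\label{T:FKV}
There is a group $\Phi(t)$ of $\nu$-preserving transformations, defined up to null sets, such that $\Phi(t,q^0)$ is a Gibbs solution whenever $q^0$ has law $\nu$.
\end{theorem}

Indeed, the cited theorem shows that the orbits are distributional solutions and that $t\mapsto\langle x\rangle^{-1/4}q(t)$ is continuous in $W^{1/4,8}(\R)$. This space embeds in the bounded continuous functions. We use nothing else about the construction of $\Phi$.

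Our first lemma says that a Gibbs solution is rarely small throughout a long window. Given $t,\ell,v>0$, define
\begin{equation}\label{m}
m(q)=\frac1{t\ell}\int_0^t\int_{\ell/4-vt'}^{3\ell/4-vt'}q(t',x)^2\,dx\,dt'.
\end{equation}

\begin{lemma}\label{L:mass}
There is $m_0>0$ so that $\PP(m(q)<m_0)\le e^{-m_0\ell}$ for every Gibbs solution $q$ and all $t,\ell,v>0$.
\end{lemma}

\begin{proof}
The operator $\LL+\xi^2$ has compact resolvent and a strictly positive quadratic form. So its lowest eigenvalue is positive; call it $4m_0$. By Jensen's inequality in $t'$, followed by \eqref{FK} and the Trotter product formula,
\[
\E e^{-\ell m(q)}\le\E\exp\Bigl\{-\int_0^{\ell/2}q(0,x)^2\,dx\Bigr\}=\bigl\langle\phi_0,e^{-\frac\ell2(\LL+\xi^2)}\phi_0\bigr\rangle\le e^{-2m_0\ell}.
\]
Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{L:couple}
For each $d\ge1$, there is a probability space carrying $q^0,q^{0,+},q^{0,-}$, each with law $\nu$, and an event $E$ with $\PP(E^c)\lesssim e^{-\eps d}$, with two properties. The processes $q^{0,+}$ and $q^{0,-}$ are independent. On $E$, we have $q^0(x)=q^{0,\pm}(x)$ whenever $\pm x\ge d$.
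\end{lemma}

\begin{proof}
Consider the joint law under $\nu$ of the restrictions to $(-\infty,-d]$ and $[d,\infty)$. By the Markov property, its total variation distance from the product of its marginals is
\[
\tfrac12\iint\phi_0(\xi)\phi_0(\xi')\bigl|e^{-2d\LL}(\xi,\xi')-\phi_0(\xi)\phi_0(\xi')\bigr|\,d\xi\,d\xi'\lesssim e^{-\eps d}.
\]
Take a maximal coupling of these two laws, and let $E$ be the event that the two pairs of half-line paths coincide. Extend the dependent pair to $q^0$. Extend the two members of the independent pair to $q^{0,-}$ and $q^{0,+}$, respectively. In each of the three cases, use the conditional law under $\nu$ and a new, independent source of randomness.
\end{proof}

\section{The Lax pair, Weyl solutions, and the difference of two solutions}\label{S:3}

We use the Lax pair $\psi_x=U\psi$, $\psi_t=V\psi$, where
\begin{gather*}
U=\kappa\sigma_3+q\sigma_1,\qquad V=V_1\sigma_1+V_2\,i\sigma_2+V_3\sigma_3,\\
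V_1=-q_{xx}+2q^3-4\kappa^2q,\qquad V_2=-2\kappa q_x,\qquad V_3=-4\kappa^3+2\kappa q^2 .
\end{gather*}
For smooth $q$ and $\eta$, one computes that
\begin{equation}\label{curv}
U_t-(V+\eta\sigma_1)_x+[U,V+\eta\sigma_1]=(q_t+q_{xxx}-6q^2q_x-\eta_x)\sigma_1+2\kappa\eta\,i\sigma_2 .
\end{equation}

To a solution of $\psi_x=U\psi$ we associate the real functions $n,J,S,Z$ given by
\[
n=|\psi_1|^2+|\psi_2|^2,\qquad J=|\psi_2|^2-|\psi_1|^2,\qquad S+iZ=2\overline{\psi_1}\psi_2 .
\]
They satisfy $n^2=J^2+S^2+Z^2$ and
\begin{equation}\label{xder}
n_x=-2aJ+2qS,\quad J_x=-2an,\quad S_x=2bZ+2qn,\quad Z_x=-2bS .
\end{equation}
When $q$ is smooth in $x$, a dot will denote the derivative of a function of $\psi$ in the direction $V\psi$. Thus
\begin{align*}
\dot n&=-2J\Re V_3+2S\Re V_1-2Z\Im V_2,\\
\dot J&=-2n\Re V_3+2Z\Im V_1-2S\Re V_2 .
\end{align*}
Substituting the values of $V_j$ and using \eqref{xder}, we obtain
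\begin{equation}\label{tder}
\dot n=\Theta_x\qtq{and}\dot J=-2a\Theta,
\end{equation}
where
\begin{equation}\label{Theta}
\begin{aligned}
\Theta&=(12b^2-4a^2+2q^2)n+8bqZ-2q_xS\\
&=(12b^2-4a^2+6q^2)n+12bqZ-2(qS)_x .
\end{aligned}
\end{equation}

\subsection{The transfer matrix}
The matrix $V$ contains two derivatives of $q$. Nevertheless, continuity of $q$ is enough to solve the Lax pair.

\begin{proposition}\label{P:T}
Let $q$ be an admissible solution. There is a continuous function $T(t,x;\kappa)\in SL(2,\C)$, entire in $\kappa$, with
\[
T(0,0;\kappa)=I,\qquad T_x=UT,\qquad T(t,x;-\kappa)=\sigma_1T(t,x;\kappa)\sigma_1,
\]
that has the following two properties.

\textup{(i)} Let $K=1+|\kappa|+\sup\{|q(t',x')|:|t'|\le|t|,\ |x'-x|\le2\}$. There is an absolute constant $C$ so that for all $\mathbf c\in\C^2$,
\begin{equation}\label{Tbound}
|T(t,x;\kappa)\mathbf c|\le Ce^{C|t|K^3}|T(0,x;\kappa)\mathbf c| .
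\end{equation}

\textup{(ii)} There are $q^j$ and $T^j$, smooth in $x$ and $C^1$ in $t$, with $T^j_x=U(q^j)T^j$, such that $q^j\to q$, $T^j\to T$, and $T^j_t-V(q^j)T^j\to0$ locally uniformly.
\end{proposition}

\begin{proof}
Let the superscript $\eps$ on $q$ and $q^3$ denote mollification in $x$ at scale $\eps<1$. Then $q^\eps$ and its $x$-derivatives are $C^1$ in time, and
\[
q^\eps_t+q^\eps_{xxx}-6(q^\eps)^2q^\eps_x=\eta^\eps_x,\qtq{where}\eta^\eps=2(q^3)^\eps-2(q^\eps)^3\to0
\]
locally uniformly. Set $U^\eps=U(q^\eps)$ and $V^\eps=V(q^\eps)+\eta^\eps\sigma_1$. Define $T^\eps$ by first solving $T^\eps_t=V^\eps T^\eps$ along $x=0$, with $T^\eps(0,0)=I$, and then solving $T^\eps_x=U^\eps T^\eps$ at each time. This matrix is entire in $\kappa$ and has determinant one. It has the stated symmetry under $\kappa\mapsto-\kappa$ because $U^\eps$ and $V^\eps$ do.

The residual $\varrho=T^\eps_t-V^\eps T^\eps$ vanishes at $x=0$. By \eqref{curv}, it satisfies $\varrho_x=U^\eps\varrho+2\kappa\eta^\eps i\sigma_2T^\eps$. The propagator of the $x$-equation is locally bounded, uniformly in $\eps$. Variation of parameters therefore gives
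\[
T^\eps_t=\bigl(V(q^\eps)+\Xi^\eps\bigr)T^\eps,\qtq{with}\Xi^\eps\to0\text{ locally uniformly in }(t,x,\kappa).
\]

Fix $t$, $x$, and $\psi=T^\eps\mathbf c$. Let $\chi(x')=\chi_0(K(x'-x))$, where $\chi_0\geq0$ is a fixed bump supported in $[-1,1]$. At times between $0$ and $t$, we have $|n_x|\le2Kn$ on $[x-1/K,x+1/K]$, so all values of $n$ on this interval are comparable. Using \eqref{tder} and the second line of \eqref{Theta}, and moving all derivatives onto $\chi$, we get
\[
\Bigl|\frac d{dt'}\int\chi n\,dx'\Bigr|\lesssim\bigl(K^3+\sup|\Xi^\eps|\bigr)\int\chi n\,dx'.
\]
By Gronwall's inequality, \eqref{Tbound} holds for $T^\eps$ with $K^3$ replaced by $K^3+o(1)$. In particular, $T^\eps$ is locally bounded uniformly in $\eps$. It is therefore equicontinuous in $x$, by the $x$-equation, and in $\kappa$, by Cauchy's estimates.

For equicontinuity in time, note that $\psi_x=U\psi$ implies
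\begin{align*}
q_x\psi&=(q\psi)_x-qU\psi,\\
q_{xx}\psi&=(q\psi)_{xx}-\bigl(2qU\psi-\tfrac12q^2\sigma_1\psi\bigr)_x+\bigl(qU^2-\tfrac12q^2\sigma_1U\bigr)\psi .
\end{align*}
Applied to $q^\eps$, this shows that $T^\eps_t$ is locally bounded in $L^\infty_tW_x^{-2,\infty}$. As $T^\eps$ is locally Lipschitz in $x$, it is locally H\"older-$\frac13$ in $t$, uniformly in $\eps$. The Arzel\`a--Ascoli theorem yields a convergent subsequence, whose limit has all the required properties.
\end{proof}

\subsection{Weyl solutions}
From now on, $a=\Re\kappa>0$ unless stated otherwise. The next lemma is standard Weyl theory.

\begin{lemma}\label{L:Weyl}
Let $q\in C(\R)$ be real and of polynomial growth. Up to scalar multiples, $\psi_x=U\psi$ has exactly one nonzero solution that is square-integrable near $+\infty$. It satisfies $J>0$. The ratio $r=\psi_1/\psi_2$ is analytic in $\kappa$, obeys $|r|<1$, and at $x$ depends only on $q|_{[x,\infty)}$. The same holds at $-\infty$, with $J<0$ and the ratio $u=\psi_2/\psi_1$. Moreover,
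\begin{equation}\label{rint}
r_x=2\kappa r+q(1-r^2),\qquad r(x)=-\int_0^\infty e^{-2\kappa\sigma}[q(1-r^2)](x+\sigma)\,d\sigma,
\end{equation}
and as $\kappa\to\infty$ in any sector $|b|\le Ca$,
\begin{equation}\label{rasym}
2\kappa r(x)\to-q(x)\qtq{and}2\kappa u(x)\to q(x).
\end{equation}
Lastly, for the solution at $+\infty$, the function $y=an/J$ satisfies
\begin{equation}\label{ybound}
a\le\frac a{1-|r(x)|^2}\le y(x)\le a+\tfrac12+\|q\|_{L^\infty([x,x+1])}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{xder}, $J$ is strictly decreasing for every nonzero solution. So the solution with $\psi(X)=(0,1)^T$ has $|\psi_1/\psi_2|<1$ on $(-\infty,X]$. Send $X\to\infty$ and apply Montel's theorem to this ratio at $x=0$. We obtain a solution, analytic in $\kappa$, with $J\ge0$ and hence $J>0$ on $\R$. It satisfies $2a\int_x^\infty n\le J(x)$. Two solutions that are square-integrable near $+\infty$ have a constant integrable Wronskian, so they are proportional. This also gives the claimed dependence on $q$. The case of $-\infty$ follows by replacing $q(x)$ with $-q(-x)$ and $\psi(x)$ with $\sigma_1\psi(-x)$.

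The Riccati equation in \eqref{rint} is immediate, and the integral formula follows from it because $r$ is bounded. The formula shows first that $r=O(1/a)$, with a constant growing polynomially in $x$, and then that \eqref{rasym} holds.

Since $y=a(1+|r|^2)/(1-|r|^2)$, only the last inequality in \eqref{ybound} needs proof. With $s=S/n\in[-1,1]$, the relations \eqref{xder} give
\begin{equation}\label{yx}
y_x=2y^2-2a^2+2qsy .
\end{equation}
Set $\theta=y-a-\|q\|_{L^\infty([x,x+1])}$. On $[x,x+1]$ we have $\theta_x\ge2\theta^2$ wherever $\theta>0$. As $\theta$ does not blow up on this interval, $\theta(x)\le\frac12$.
\end{proof}

Now let $q$ be an admissible solution. We write $r(t,x)$ and $u(t,x)$ for the ratios associated with $q(t)$, and $r_0,u_0$ for their values at $(0,0)$. For the rest of the paper,
\[
\psi(t,x)=T(t,x)\,(r_0,1)^T,
\]
and $n,J,S,Z$ refer to this solution. At time zero, $J_x\le-2aJ$ gives $\int_x^\infty n\lesssim_a e^{-2ax}$ for $x\geq0$. In \eqref{Tbound} we have $K^3\lesssim\langle x\rangle^{3/4}$. Hence $\psi(t,\cdot)$ is square-integrable near $+\infty$ for every $t$. By Lemma~\ref{L:Weyl},
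\[
\psi=f\cdot(r,1)^T,\qtq{with}f(0,0)=1,\quad f\neq0,\quad J>0 .
\]
In the same way, $T(t,x)(1,u_0)^T$ is a multiple of $(1,u)^T$. We let $\log f$ denote the continuous branch on $\R^2\times\{a>0\}$ that vanishes at $(t,x)=(0,0)$. It is analytic in $\kappa$. We also set
\[
y=an/J,\qquad s=S/n,\qquad z=Z/n,\qquad p=r_x=2\kappa r+q(1-r^2).
\]
Directly from the $x$-equation,
\begin{equation}\label{logx}
\partial_x\log J=-2y\qtq{and}\partial_x\log f=-\kappa+qr .
\end{equation}

\begin{lemma}[Two conservation laws]\label{L:cons}
In the sense of distributions on $\R^2$,
\begin{align}
\partial_t\log J&=-2y\Lambda+2\partial_x(y^2+2qsy),\label{logJ}\\
\partial_t\log f&=4\kappa^3-6\kappa p^2+E_0+\partial_xE_1-\partial_x^2(qr),\label{logf}
\end{align}
where
\begin{gather*}
\Lambda=12b^2-8a^2+6q^2+12bqz-4q^2s^2+4(y+qs)^2,\\
E_0=2q^3r-2\kappa q^2r^2+(q^2r-6\kappa qr^2)p,\qquad E_1=\tfrac32(p+qr^2)^2-\tfrac32q^2r^2 .
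\end{gather*}
Moreover,
\begin{equation}\label{Lambda}
\Lambda\ge3b^2-8a^2+q^2+\tfrac12y^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the right-hand sides, the expressions to which the derivatives are applied, as well as the remaining terms, are continuous functions of $(q,\psi)$ on $\{J>0\}$. On any compact set, $T^j(r_0,1)^T$ has $J>0$ for large $j$. By Proposition~\ref{P:T}(ii), it therefore suffices to prove the identities when $q$ is smooth, $\psi_x=U\psi$, $J>0$, and $\partial_t$ is replaced by the dot derivative.

From \eqref{xder}, $a(qS)_x/J=(qsy)_x-2qsy^2$. Hence
\[
a\Theta/J=y(12b^2-4a^2+6q^2+12bqz)+4qsy^2-2(qsy)_x .
\]
By \eqref{yx},
\[
4qsy^2=4y\bigl[(y+qs)^2-q^2s^2-a^2\bigr]-(y^2)_x .
\]
As $\dot J/J=-2a\Theta/J$, this proves \eqref{logJ}.

Next, $\dot f/f=(V_1-V_2)r-V_3$, that is,
\[
\dot f/f=4\kappa^3-q_{xx}r+2\kappa q_xr+2q^3r-2\kappa q(2\kappa r+q).
\]
We have $2\kappa r+q=p+qr^2$ and $q_xr=(qr)_x-qp$. Differentiating the Riccati equation gives $qp_x=2\kappa qp-q^2rp+\frac12[q^2(1-r^2)]_x$, and so
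\[
-q_{xx}r=-(qr)_{xx}+\bigl[2qp-\tfrac12q^2(1-r^2)\bigr]_x-2\kappa qp+q^2rp .
\]
Together, these yield
\begin{align*}
\dot f/f={}&4\kappa^3-6\kappa qp+2q^3r-2\kappa q^2r^2+q^2rp\\
&+\bigl[2qp+2\kappa qr-\tfrac12q^2(1-r^2)\bigr]_x-(qr)_{xx}.
\end{align*}
Substituting $q=p-2\kappa r+qr^2$ gives $-6\kappa qp=-6\kappa p^2+(6\kappa^2r^2)_x-6\kappa qr^2p$. Finally, using $2\kappa r=p+qr^2-q$, we find
\[
2qp+2\kappa qr-\tfrac12q^2(1-r^2)+6\kappa^2r^2=E_1 .
\]
This proves \eqref{logf}.

For \eqref{Lambda}, use $12bqz\ge-9b^2-4q^2z^2$ and $s^2+z^2\le1$ to get $\Lambda\ge3b^2-8a^2+2q^2+4(y+qs)^2$. Then use $\frac12y^2\le(y+qs)^2+q^2$.
\end{proof}

\subsection{A monotonicity formula}
The following estimate expresses the fact that the waves move to the left.

\begin{proposition}\label{P:mono}
There is an absolute constant $C_0\ge4$ with the following property. Let $q$ be an admissible solution, $t>0$, $0<v\le a^2$, and $\ell\ge1/a$. Then, with $m(q)$ as in \eqref{m},
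\begin{equation}\label{mono}
J(t,x)\le\exp\bigl\{-2a\ell+at\bigl(C_0a^2-6b^2-m(q)\bigr)\bigr\}\qtq{for all}x\ge2\ell-vt .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\zeta_0\in C_c^\infty((0,1))$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $[\frac14,\frac34]$. Put $\zeta(t',x)=\zeta_0((x+vt')/\ell)$. By \eqref{logx}, the motion of this weight contributes $2v\int\zeta^3y\le2a^2\int\zeta^3y$ to the derivative below. So \eqref{logJ} and \eqref{Lambda} give
\[
\frac d{dt'}\int\zeta^3\log J\,dx\le\int-\zeta^3y\bigl(6b^2+2q^2+y^2-18a^2\bigr)+6\zeta^2|\zeta_x|\bigl(y^2+2|q|y\bigr)\,dx .
\]
We have $12\zeta^2|\zeta_x||q|y\le\zeta^3q^2y+36\zeta\zeta_x^2y$. By Young's inequality,
\[
-(\zeta y)^3+18(a\zeta)^2(\zeta y)+6|\zeta_x|(\zeta y)^2+36\zeta_x^2(\zeta y)\le C\bigl(a^3\zeta^3+|\zeta_x|^3\bigr).
\]
Now use $y\ge a$, $\int|\zeta_x|^3\lesssim\ell^{-2}\le a^3\ell$, and $\frac\ell2\le\int\zeta^3\le\ell$. It follows that the average $I(t')=\int\zeta^3\log J\,dx\big/\int\zeta^3dx$ satisfies
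\[
I(t)\le I(0)+at\bigl(C_0a^2-6b^2-m(q)\bigr).
\]
Recall that $\partial_x\log J\le-2a$. At time zero the weight is supported in $[0,\ell]$, so $I(0)\le\log J(0,0)\le0$. At time $t$ it is supported to the left of $\ell-vt$, so $\log J(t,x)\le I(t)-2a\ell$ for $x\geq 2\ell-vt$.
\end{proof}

\subsection{The difference of two solutions}
Let $\delta=C_0^{-1/2}\le\frac12$. Given $a_0>0$, define the sector and the contour
\[
\Sigma=\{\kappa\ne0:a\ge\delta|b|\}\qtq{and}\Gamma=\{\kappa:a=\max(a_0,\delta|b|)\},
\]
with $\Gamma$ oriented upward. Far from the origin, $\Gamma$ coincides with the boundary of $\Sigma$.

Let $q$ and $\tilde q$ be admissible solutions with $q(0,x)=\tilde q(0,x)$ for $x\ge0$. Objects associated with $\tilde q$ carry a tilde. Then $r_0=\tilde r_0$, while in general $u_0\neq\tilde u_0$. Define
\[
\omega(t,x;\kappa)=\frac{(\tilde u_0-u_0)\,f(t,x)\tilde f(t,x)}{(1-r_0u_0)(1-r_0\tilde u_0)},
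\]
which is analytic for $a>0$. Let $Q$ be any common bound for $|q(0)|$ on $[0,1]$ and for $|q(t)|$ and $|\tilde q(t)|$ on $[x,x+1]$. We have $|f|^2=J/(1-|r|^2)$, and each factor in the denominator of $\omega$ has modulus at least $\frac12(1-|r_0|^2)$. So \eqref{ybound} gives
\begin{equation}\label{omega}
|\omega|\le8\Bigl(1+\frac{Q+1}a\Bigr)^3\sqrt{J(t,x)\tilde J(t,x)} .
\end{equation}

\begin{proposition}\label{P:formula}
Let $q,\tilde q$ be as above, $t>0$, and $x>-a_0^2t$. Suppose that $\rho:=f(t,x)/\tilde f(t,x)\to1$ as $\kappa\to\infty$ in $\Sigma$. Then
\begin{equation}\label{formula}
q(t,x)-\tilde q(t,x)=\frac i\pi\int_\Gamma\omega\,(1+r\tilde r)\,d\kappa,
\end{equation}
where the integrand is evaluated at $(t,x)$.
\end{proposition}

\begin{proof}
On the boundary of $\Sigma$ we have $C_0a^2=b^2$. Apply \eqref{mono} with $v=a_0^2$ and $\ell=\frac12(x+vt)$. Together with \eqref{omega}, it shows that $\omega$ decays exponentially along both boundary rays.

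Consider $M(\kappa)=T(t,x;\kappa)\tilde T(t,x;\kappa)^{-1}$. By Proposition~\ref{P:T}, this is entire, satisfies $|M|\le Ce^{C|\kappa|^3}$, and obeys $M_{21}(-\kappa)=M_{12}(\kappa)$. We compute it for $a>0$. Put $W=1-ru$ and $W_0=1-r_0u_0$. Since $T$ preserves both Weyl solutions and has determinant one,
\[
T\begin{bmatrix}1&r_0\\u_0&1\end{bmatrix}=\begin{bmatrix}1&r\\u&1\end{bmatrix}\begin{bmatrix}W_0/(fW)&0\\0&f\end{bmatrix},
\]
and likewise for $\tilde T$. Because $r_0=\tilde r_0$, we have
\[
\begin{bmatrix}1&r_0\\u_0&1\end{bmatrix}^{-1}\begin{bmatrix}1&\tilde r_0\\\tilde u_0&1\end{bmatrix}=\frac1{W_0}\begin{bmatrix}\tilde W_0&0\\\tilde u_0-u_0&W_0\end{bmatrix}.
\]
Therefore
\[
M=\begin{bmatrix}1&r\\u&1\end{bmatrix}\begin{bmatrix}1/(\rho W)&0\\\omega&\rho/\tilde W\end{bmatrix}\begin{bmatrix}1&-\tilde r\\-\tilde u&1\end{bmatrix},
\]
and in particular,
\[
M_{21}=\frac u{\rho W}-\frac{\rho\tilde u}{\tilde W}+\omega,\qquad M_{12}=\frac{\rho r}{\tilde W}-\frac{\tilde r}{\rho W}-\omega r\tilde r .
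\]
Let $A=\frac12[q(t,x)-\tilde q(t,x)]$. By \eqref{rasym} and the hypothesis on $\rho$, as $\kappa\to\infty$,
\begin{equation}\label{Masym}
\begin{aligned}
\kappa\bigl[M_{21}(\kappa)-\omega(\kappa)\bigr]&\to A&&\text{in }\Sigma,\\
\kappa\bigl[M_{21}(\kappa)+(\omega r\tilde r)(-\kappa)\bigr]&\to A&&\text{in }{-\Sigma}.
\end{aligned}
\end{equation}

The rest of the plane consists of two sectors of opening $2\arctan\delta<\frac\pi3$. The function $\kappa M_{21}(\kappa)$ is entire of order at most three, and it tends to $A$ along all four boundary rays. By the Phragm\'en--Lindel\"of principle it is bounded in the two sectors. By Lindel\"of's theorem it then tends to $A$ uniformly in them; see \cite[\S\S5.61--5.64]{T}.

Now integrate $M_{21}$ around the circle $|\kappa|=R$. Use \eqref{Masym} on the right and left arcs, and change variables $\kappa\mapsto-\kappa$ on the left one. We obtain
\[
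0=2\pi iA+o(1)+\int_{\{|\kappa|=R\}\cap\Sigma}\omega(1+r\tilde r)\,d\kappa .
\]
By Cauchy's theorem, the arc may be replaced by $\Gamma\cap\{|\kappa|\le R\}$. Sending $R\to\infty$ proves \eqref{formula}.
\end{proof}

\section{One-sided dependence on the initial data}\label{S:4}

We first verify the hypothesis of Proposition~\ref{P:formula}. Because $q$ is rough, the term $6\kappa p^2$ in \eqref{logf} does not vanish as $\kappa\to\infty$. However, it converges to a constant, which reflects the quadratic variation of $q$ and is the same for all Gibbs solutions.

\begin{lemma}\label{L:rho}
Let $q$ be a Gibbs solution and fix $(t,x)\in\R^2$. Almost surely,
\[
h(t,x;\kappa):=\log f(t,x;\kappa)-4\kappa^3t+\kappa x+\tfrac32t\to0\qtq{as}\kappa\to\infty\text{ in }\Sigma .
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty((0,1))$ with $\int\chi=1$. We have $h(0,0)=0$ and $h_x=qr$. By \eqref{logf},
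\begin{equation}\label{hint}
\int\chi\,[h(t)-h(0)]\,dx'=\int_0^t\!\!\int\chi\bigl(\tfrac32-6\kappa p^2+E_0\bigr)-\chi'E_1-\chi''qr\,dx'\,dt'.
\end{equation}
These relations determine $h$ as a measurable function of $q$. We claim that
\begin{equation}\label{hmean}
\E|h(t,x;\kappa)|\lesssim_{t,x}|\kappa|^{-1/2}\qtq{for}|\kappa|\ge1\text{ and }2a\ge\delta|b| .
\end{equation}
Each integrand above depends on $q$ at a single time, so we may fix the time and work with a sample of $\nu$. Note that $a\approx|\kappa|$.

By \eqref{rint} and Minkowski's inequality, $\|r(x)\|_k\lesssim_k|\kappa|^{-1}$ for all $k<\infty$. Inserting this in \eqref{rint} again gives
\[
p(x)=-2\kappa\int_0^\infty e^{-2\kappa\sigma}[q(x+\sigma)-q(x)]\,d\sigma+O(|\kappa|^{-2})\qtq{in}L^2(d\PP).
\]
By Proposition~\ref{P:facts}(iii), for $x\geq0$ we deduce that
\[
\|p(x)-g(x)\|_2\lesssim|\kappa|^{-1},\qtq{where}g(x)=-\int_x^\infty e^{-2\kappa(x'-x)}\,dB(x').
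\]
The process $g$ is a centered Gaussian process with
\[
\E g(x)^2=\frac1{4\kappa}\qtq{and}\bigl|\E g(x)\overline{g(x')}\bigr|=\frac{e^{-2a|x-x'|}}{4a}.
\]
In particular, $\|p\|_2\lesssim|\kappa|^{-1/2}$. It follows that
\[
\|qr\|_1+\|E_0\|_1+\|E_1\|_1\lesssim|\kappa|^{-1}\qtq{and}\|\kappa(p^2-g^2)\|_1\lesssim|\kappa|^{-1/2}.
\]
Finally, Wick's formula gives
\[
\E\Bigl|\int\chi\,(6\kappa g^2-\tfrac32)\,dx\Bigr|^2\lesssim\frac{|\kappa|^2}{a^2}\iint|\chi(x)\chi(x')|e^{-4a|x-x'|}\,dx\,dx'\lesssim|\kappa|^{-1}.
\]
These estimates bound \eqref{hint} and the integrals of $h_x$ over bounded intervals, and so prove \eqref{hmean}.

As $h$ is analytic, its supremum over $\Sigma\cap\{2^j\le|\kappa|\le2^{j+1}\}$ is bounded by a constant times the average of $|h|$ over $\{2a\geq\delta|b|\}\cap\{2^{j-1}\le|\kappa|\le2^{j+2}\}$. By \eqref{hmean}, this supremum has expectation $O(2^{-j/2})$. Summing in $j$ proves the lemma.
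\end{proof}

\begin{theorem}[One-sided dependence]\label{T:one}
There are $c,v>0$ with the following property. Let $q$ and $\tilde q$ be Gibbs solutions on the same probability space. Let $E$ be an event on which $q(0)=\tilde q(0)$ throughout $[x_0,\infty)$. Then
\begin{equation}\label{one}
\E\Bigl[\ind_E\,\|q(t)-\tilde q(t)\|^k_{L^\infty([x,x+1])}\Bigr]\lesssim_ke^{-c(x-x_0+vt)}
\end{equation}
for all $t\ge0$, $x\in\R$, and $1\le k<\infty$.
\end{theorem}

\begin{proof}
By translation, we may take $x_0=0$. With $m_0$ from Lemma~\ref{L:mass}, choose
\[
a_0=(m_0/C_0)^{1/2},\qquad v=a_0^2,\qquad\ell=\tfrac12(x+vt).
\]
If $\ell<1/a_0$, then \eqref{one} follows from Proposition~\ref{P:facts}(i). If $\ell\geq1/a_0$ and $t=0$, the left-hand side vanishes. So assume that $\ell\ge1/a_0$ and $t>0$.

Let $E'$ be the event that both $m(q)\ge m_0$ and $m(\tilde q)\ge m_0$. Its complement has probability at most $2e^{-m_0\ell}$. By Cauchy--Schwarz, this complement contributes $O(e^{-m_0\ell/2})$ to \eqref{one}.

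On $\Gamma$ we have $a\geq a_0$ and $C_0a^2\le m_0+b^2$. So on $E'$, Proposition~\ref{P:mono} gives
\[
J(t,x')\le e^{-2a\ell}\qtq{and}\tilde J(t,x')\le e^{-2a\ell}\qtq{for all}x'\ge x\text{ and }\kappa\in\Gamma .
\]
By Lemma~\ref{L:rho}, almost surely on $E$, Proposition~\ref{P:formula} applies at $(t,x')$ for every rational $x'\in[x,x+1]$. Let
\[
Q=\|q(0)\|_{L^\infty([0,1])}+\|q(t)\|_{L^\infty([x,x+2])}+\|\tilde q(t)\|_{L^\infty([x,x+2])}.
\]
By \eqref{formula}, \eqref{omega}, and continuity, almost surely on $E\cap E'$,
\[
\|q(t)-\tilde q(t)\|_{L^\infty([x,x+1])}\lesssim(1+Q)^3\int_\Gamma e^{-2a\ell}\,|d\kappa|\lesssim(1+Q)^3e^{-a_0\ell}.
\]
The moments of $Q$ are bounded uniformly in $t$ and $x$. This proves \eqref{one} with $c=\min\{a_0/2,\,m_0/4\}$.
\end{proof}

Sending $x_0\to-\infty$, and using reflection for negative times, we obtain the following. For uniqueness theorems in deterministic classes, see \cite{CKV,Ou}.

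\begin{corollary}\label{C:unique}
Every Gibbs solution satisfies $q(t)=\Phi(t,q(0))$ almost surely. Consequently, all Gibbs solutions have the same law, and this law is invariant under translations of $\R^2$.
\end{corollary}

Next we separate the past from the future. We may decrease $c$ so that $c\le\eps$, where $\eps$ is as in Lemma~\ref{L:couple}.

\begin{corollary}[Decoupling]\label{C:dec}
For each $d\ge1$, there are Gibbs solutions $q,q^+,q^-$ and an event $E$ with $\PP(E^c)\lesssim e^{-cd}$ such that the following hold. The solutions $q^+$ and $q^-$ are independent. On $E$, we have $q(0,x)=q^\pm(0,x)$ for $\pm x\ge d$. For $t\ge0$ and $x\in\R$,
\begin{equation}\label{dec1}
\E\Bigl[\ind_E\,\|q(\pm t)-q^\pm(\pm t)\|^k_{L^\infty(\pm[x,x+1])}\Bigr]\lesssim_ke^{-c(x+vt-d)} .
\end{equation}
Moreover, for each local observable $F$,
\begin{equation}\label{dec2}
\bigl\|F(q(\pm t,\cdot\pm x))-F(q^\pm(\pm t,\cdot\pm x))\bigr\|_k\lesssim_{F,k}e^{-\frac{cd}{2k}}+e^{-\frac c{2k}(x+vt-d)} .
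\end{equation}
\end{corollary}

\begin{proof}
Apply $\Phi$ to the data from Lemma~\ref{L:couple}. Then \eqref{dec1} is Theorem~\ref{T:one}, applied to $(q,q^+)$ and to the reflections of $(q,q^-)$. To get \eqref{dec2}, split the expectation between $E$ and $E^c$ and use Cauchy--Schwarz and Proposition~\ref{P:facts}(i).
\end{proof}

\section{Mixing and the Bernoulli property for mKdV}\label{S:5}

By Corollary~\ref{C:unique}, we may compute with any Gibbs solution and translate it freely.

\subsection{Decay of correlations}

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(a)}]
We may assume that $G$ has mean zero. Let $d=\frac13(x+vt-R)$. If $d<1$, the claim follows from Cauchy--Schwarz. Otherwise, translate in space by $R+d$. Then $G$ depends only on $(-\infty,-d]$, and $x$ is replaced by $x'=x-R-d$, which satisfies $x'+vt-d=d$.

Take $q,q^\pm,E$ from Corollary~\ref{C:dec} and abbreviate
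\[
F_*=F(q(t,\cdot+x')),\quad F_+=F(q^+(t,\cdot+x')),\quad G_*=G(q(0)),\quad G_-=G(q^-(0)).
\]
By independence, $\E[F_+G_-]=0$. Also $G_*=G_-$ on $E$. So \eqref{dec2} gives
\[
|\E[F_*G_*]|\le\|F_*-F_+\|_2\|G_*\|_2+2\|F_+\|_4\PP(E^c)^{1/4}\|G_*\|_2\lesssim_Fe^{-cd/4}\|G\|_{L^2(\nu)}.
\]
This is \eqref{E:main}, with $c/12$ in place of $c$.
\end{proof}

The next result shows that the decay cannot be uniform in $x$.

\begin{proposition}\label{P:lower}
There is a constant $C$ so that for all $t\ge1$,
\[
\sup_{|x|\le Ct}\bigl|\E[q(t,x)q(0,0)]\bigr|\ge\frac1{Ct}.
\]
\end{proposition}

\begin{proof}
Fix a nonzero, nonnegative $\chi\in C_c^\infty((0,1))$. For $L\geq 1$, let $Y(t)=\int\chi(x/L)q(t,x)\,dx$. By \eqref{FK}, the spatial covariance of $q$ is positive, so $\|Y(0)\|_2^2\gtrsim L$. The functions $\xi\phi_0$ and $\xi^3\phi_0$ are orthogonal to $\phi_0$. So $q$ and $q^3$ have mean zero and exponentially decaying spatial covariances. Since
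\[
Y'(t)=\int L^{-3}\chi'''(x/L)\,q-2L^{-1}\chi'(x/L)\,q^3\,dx,
\]
we get $\|Y(t)-Y(0)\|_2\lesssim tL^{-1/2}$. Taking $L$ to be a large multiple of $t$ gives $\E[Y(t)Y(0)]\gtrsim L$. On the other hand, $\E[Y(t)Y(0)]\lesssim L^2\sup_{|x|\le L}|\E[q(t,x)q(0,0)]|$.
\end{proof}

\subsection{The Bernoulli property}
Let $(X_n)_{n\in\mathbb Z}$ be a stationary process with finitely many states. Let $\Delta(N)$ be the total variation distance between the joint law of $(X_n)_{n\le-N}$ and $(X_n)_{n\ge N}$ and the product of their laws. The process is called \emph{weak Bernoulli} if $\Delta(N)\to0$. We use three classical theorems.
\begin{enumerate}
\item A weak Bernoulli process is isomorphic to a Bernoulli shift \cite{FO}.
\item An automorphism of a Lebesgue space that is generated by an increasing sequence of Bernoulli factors is a Bernoulli shift, possibly of infinite entropy \cite{O1}.
\item Two flows whose time-one maps are Bernoulli shifts of the same entropy, finite or infinite, are isomorphic \cite{O2}.
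\end{enumerate}
A flow as in (3) is called a \emph{Bernoulli flow}. The group law for $\Phi$ holds up to null sets and its orbits are continuous. By Mackey's theorem \cite{Ma}, it may thus be realized as a measurable flow on a Lebesgue space.

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(b)}]
Fix $\tau>0$ and nonempty finite sets $\mathcal X,\mathcal Y\subset\R$. Let $\mathcal P$ be the partition of $C(\R)$ generated by the events $\{q(x)\le\xi\}$ with $x\in\mathcal X$ and $\xi\in\mathcal Y$. Let $X_n$ be the atom containing $q(n\tau)$. We claim that
\begin{equation}\label{WB}
\Delta(N)\lesssim_{\mathcal X,\tau}|\mathcal Y|\,e^{-cv\tau N/4}.
\end{equation}

We may assume that $d:=v\tau N/2\ge1$. Apply Corollary~\ref{C:dec} and define $X_n^\pm$ from $q^\pm$. For $n\ge N$, let $\theta_n=e^{-c(v\tau n-d)/2}$. If $X_n\ne X_n^+$, then for some $x\in\mathcal X$, either $q(n\tau,x)$ lies within $\theta_n$ of $\mathcal Y$, or $|q-q^+|(n\tau,x)>\theta_n$. As $q(n\tau,x)$ has a bounded density, \eqref{dec1} yields
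\[
\PP\bigl(E\cap\{X_n\ne X_n^+\}\bigr)\lesssim_{\mathcal X}|\mathcal Y|\theta_n+\theta_n^{-1}e^{-c(v\tau n-d)}\lesssim|\mathcal Y|\theta_n .
\]
The same bound holds for $X_{-n}$ and $X^-_{-n}$. Sum over $n\ge N$ and add $\PP(E^c)$. Outside an event whose probability is bounded by the right-hand side of \eqref{WB}, we have $X_{\pm n}=X^\pm_{\pm n}$ for all $n\ge N$. The sequences $(X^-_n)_{n\le-N}$ and $(X^+_n)_{n\ge N}$ are independent and have the correct laws. This proves \eqref{WB}.

By (1), the factor of $\Phi(\tau)$ generated by $\mathcal P$ is Bernoulli. As $\mathcal X$ and $\mathcal Y$ increase to $\mathbb Q$, the partitions $\mathcal P$ increase and generate the Borel $\sigma$-algebra. By (2), $\Phi(\tau)$ is a Bernoulli shift.

It remains to show that the entropy $\mathsf h$ of $\Phi(1)$ is infinite. The key point is that the exponent in \eqref{WB} does not depend on $\mathcal X$. Take $\tau=1$, fix $\mathcal X$ with $k$ elements, and let $\mathcal Y=\{j/K:|j|\le K^2\}$ for a large integer $K$. Then $|\mathcal P|\le(2K^2+2)^k$. The atoms on which all $k$ values lie in $(-K,K]$ have total probability $1-o(1)$. By Proposition~\ref{P:facts}(i), each has probability $O(K^{-k})$. Hence the Shannon entropy satisfies $H(X_0)\ge(k-o(1))\log K$ as $K\to\infty$.

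Choose $N=\lceil12\log K/(cv)\rceil$, so that $\Delta(N)\lesssim_{\mathcal X}1/K$. By Fano's inequality, two laws on $\mathcal P$ at total variation distance $\theta$ have entropies differing by at most $\log2+\theta\log|\mathcal P|$. Apply this to the conditional and unconditional laws of $X_{-N}$, and average. As $\Phi(2N)$ has entropy $2N\mathsf h$, we get
\begin{align*}
2N\mathsf h\ge H(X_{-N}\mid X_N,X_{3N},\dots)&\ge H(X_0)-\log2-\Delta(N)\log|\mathcal P|\\
&\ge(k-o(1))\log K .
\end{align*}
Sending $K\to\infty$ gives $\mathsf h\ge kcv/24$. Since $k$ is arbitrary, $\mathsf h=\infty$.
\end{proof}

\subsection{The central limit theorem}
We use the method of cumulants, as in \cite{BG}.

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(c)}]
Let $k\ge2$ and $t_1\le\dots\le t_k$. Let $\gamma=t_{j+1}-t_j$ be the largest gap, so that $\gamma\ge(t_k-t_1)/k$. We claim that the joint cumulant of $F(q(t_1)),\dots,F(q(t_k))$ is $O_{F,k}(e^{-cv\gamma/(8k)})$.

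The cumulant is multilinear and is bounded by a constant times the product of the $L^k(d\PP)$ norms. So we may assume that $d:=v\gamma/4\ge1$. Translate in time so that $t_{j+1}=-t_j$, and apply Corollary~\ref{C:dec}. Replace $q$ by $q^-$ at the first $j$ times and by $q^+$ at the others. By \eqref{dec2}, this changes the cumulant by $O(e^{-cd/(2k)})$. After the replacement the cumulant vanishes, because the variables fall into two independent groups. This proves the claim.

Integrating, we find that the $k$th cumulant of $\int_0^tF(q(t'))\,dt'$ is $O(t)$ for each $k\geq2$. After division of the integral by $\sqrt t$, the cumulants of order $k\ge3$ tend to zero. The variance converges to $\int_\R\Cov(F(q(t')),F(q^0))\,dt'$. The method of moments completes the proof.
\end{proof}

\section{Mixing and the Bernoulli property for KdV}\label{S:6}

By \cite[Proposition~7.4]{FKV}, the Miura map $q\mapsto w=q'+q^2$ is injective on a set of full $\nu$-measure. The \eqref{kdv} flow on the image measure is defined in \cite[\S7.2]{FKV} as the push-forward of $\Phi$. Its orbits solve \eqref{kdv} in the sense of the green solutions of \cite[Theorem~7.6]{FKV}.

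\begin{proof}[Proof of Theorem~\ref{T:kdv}]
The Miura map is an isomorphism between the two measure-preserving flows. So the first claim follows from Theorem~\ref{T:main}(b). For $\varphi\in C_c^\infty(\R)$, the pairing
\[
\langle\varphi,w\rangle=\int-\varphi'q+\varphi q^2\,dx
\]
is a local observable of $q$. So is every Lipschitz or polynomial function of finitely many such pairings. The remaining claims follow from parts (a) and (c) of Theorem~\ref{T:main}.
\end{proof}

\end{document}
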